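\documentclass{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\bD}{\mathbf D}
\allowdisplaybreaks
\begin{document}
\title[Two weight singular values]{Two weight singular value estimates for Calder\'on--Zygmund operators on spaces of homogeneous type}
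\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider two locally finite measures $\sigma$ and $\omega$, without common point masses, on a space of homogeneous type, and a smooth elliptic singular integral $T:L^2(\sigma)\to L^2(\omega)$. We show that Muckenhoupt and testing conditions govern the whole sequence of singular values $s_n$ of $T$. Let $t_n$ be the highest level that the sum of the Muckenhoupt and testing constants reaches simultaneously on $n$ separated annuli. Then for every $\beta>0$,
\[
t_{2n}\lesssim(s_1\cdots s_n)^{1/n},\qquad s_n\lesssim\max_{k\le n}(k/n)^\beta t_k .
\]
No pivotal, energy or doubling condition is imposed on the measures. We also characterize membership of $T$ in every Schatten class $S_p$, $0<p<\infty$, and for this the Muckenhoupt constants alone suffice. The results apply to the Riesz transforms in all dimensions and to the Cauchy--Szeg\H{o} projection. For $p\ge2$ the Schatten criterion holds for every elliptic Calder\'on--Zygmund kernel on every complete space of homogeneous type.
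\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Statement of Main Results}

Sawyer \cite{S} showed that the norm of a fractional integral between two weighted spaces can be read off from its action on indicators. Nazarov, Treil and Volberg \cite{NTV} proposed the same principle for singular integrals. For the Hilbert transform it was established by Lacey, Sawyer, Shen and Uriarte-Tuero \cite{LSSU} and Lacey \cite{L}, and Hyt\"onen \cite{H1} later allowed common point masses.

\medskip
\noindent{\bf Theorem A.} {\it If $\sigma$ and $\omega$ have no common point mass, then the Hilbert transform maps $L^2(\sigma)$ to $L^2(\omega)$ exactly when the Poisson $A_2$ condition and the two interval testing conditions hold.}
\medskip

For other operators the results in the literature need a further hypothesis. Duong, Li, Sawyer, Vempati, Wick and Yang \cite{DLSVWY}, whose paper is our starting point, treat spaces of homogeneous type under a pivotal side condition. In $\mathbb R^N$ one may assume energy conditions \cite{SSU}, doubling \cite{ASU}, or that one measure lives on a curve \cite{LSSUW,LSSW}. In the last setting, Li, Shen, Wen, Wick and Wu \cite{LSWWW} recently estimated the essential norm of the Riesz transforms as well.

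The norm and the essential norm are the first term and the limit of the sequence of singular values
\[
s_n=s_n(T):=\inf\{\|T-F\|_{L^2(\sigma)\to L^2(\omega)}:\operatorname{rank}F<n\}.
\]
Our purpose is to estimate this entire sequence, from both sides, for arbitrary measures. The estimates known to us concern more special situations. These include Hardy operators \cite{EEH}, Hankel operators \cite{P}, and weakly singular kernels on regular measures \cite{BS,RT}. They also include commutators, either unweighted \cite{JW,RS,H2} or with Muckenhoupt weights \cite{LLWW,LLSW,HQ}.

Throughout, $(X,d)$ is a complete metric space with a doubling measure $\mu$ of upper dimension $N$. (A quasi-metric is equivalent to a power of a metric \cite{MS}.) We fix $\alpha<1$ and put
\[
\lambda(x,r):=\mu(B(x,r))^{1-\alpha},\qquad\lambda(x,y):=\lambda(x,d(x,y)).
\]
The classical Calder\'on--Zygmund case is $\alpha=0$. The \emph{weights} $\sigma,\omega$ are locally finite positive Borel measures with no common point mass.

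\begin{definition}\label{d:kernel}
A \emph{kernel} is a Borel function $K(x,y)$, $x\ne y$, with values in some $\mathbb C^q$, such that $|K(x,y)|\lesssim1/\lambda(x,y)$. It is \emph{elliptic} if $|K(x,y)|\approx1/\lambda(x,y)$. It is a \emph{Calder\'on--Zygmund kernel} if, for some $\kappa\in(0,1]$ and all $d(x,x')\le d(x,y)/2$,
\[
|K(x,y)-K(x',y)|+|K(y,x)-K(y,x')|\lesssim\Big(\frac{d(x,x')}{d(x,y)}\Big)^\kappa\frac1{\lambda(x,y)} .
\]
A Calder\'on--Zygmund kernel is \emph{smooth} if the following two conditions hold.
\begin{enumerate}
\item For some $\gamma>0$ we have $\lambda(x,r)\lesssim(r/R)^\gamma\lambda(x,R)$ whenever $r\le R$.
\item For every $m>0$ there are $\kappa'\ge\kappa$ and a finite dimensional space $\cP_m$ of continuous functions, containing the constants, such that
\begin{equation}\label{e:poly}
(r'/r)^{\kappa'}\osc_Bp\lesssim\osc_{B'}p\lesssim(r'/r)^\kappa\osc_Bp
\end{equation}
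for $p\in\cP_m$ and balls $B'\subset B$ of radii $r'\le r$, and such that for $d(y,z)\ge2r$,
\begin{equation}\label{e:taylor}
\inf_{p\in\cP_m}\ \sup_{x\in B(z,r)}|K(x,y)-p(x)|\lesssim\Big(\frac r{d(y,z)}\Big)^m\frac1{\lambda(z,y)} .
\end{equation}
We require \eqref{e:taylor} for each component of $K(x,y)$ and of $K(y,x)$. The constants may depend on $m$.
\end{enumerate}
\end{definition}

Here $\osc_Bp:=\sup_{x,x'\in B}|p(x)-p(x')|$. In the examples, $\cP_m$ consists of polynomials and \eqref{e:taylor} is Taylor's formula. A bounded operator $T:L^2(\sigma)\to L^2(\omega;\mathbb C^q)$ \emph{has kernel $K$} if
\[
\langle Tf,g\rangle_\omega=\iint K(x,y)f(y)\cdot\overline{g(x)}\,d\sigma(y)\,d\omega(x)
\]
whenever $f$ and $g$ have bounded supports at positive distance. We write $T_E:=1_ET1_E$.

Two quantities are attached to a Borel set $E$. Let $d\pi:=\lambda(x,y)^{-2}d\omega(x)d\sigma(y)$. The \emph{Muckenhoupt constant} of $E$ is given by
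\[
\cA(E)^2:=\sup_B\Big[\pi\big((E\cap B)\times(E\setminus2B)\big)+\pi\big((E\setminus2B)\times(E\cap B)\big)\Big],
\]
where $B$ runs over all balls. This is the one-tailed $A_2$ constant of the weights restricted to $E$. The \emph{testing constant} of $E$ is
\[
\cT(E):=\sup_B\frac{\|T1_{E\cap B}\|_{L^2(E\cap B,\omega)}}{\sigma(E\cap B)^{1/2}}+\sup_B\frac{\|T^*1_{E\cap B}\|_{L^2(E\cap B,\sigma)}}{\omega(E\cap B)^{1/2}},
\]
with $T^*$ taken componentwise and $0/0=0$.

An \emph{annulus} is a set $A=A(z;r,R):=\{x:r\le d(x,z)<R\}$ with $0\le r<R\le\infty$. Thus balls and $X$ itself are annuli. Its dilates are $\Lambda A:=A(z;r/\Lambda,\Lambda R)$. We fix a large $\Lambda$, depending only on $X$ and $K$, and for any set function $\varphi$ we define
\begin{equation}\label{e:pack}
\varphi_n:=\sup\Big\{\min_{i\le n}\varphi(A_i):\ \Lambda A_1,\dots,\Lambda A_n\text{ pairwise disjoint}\Big\}.
\end{equation}
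The \emph{Muckenhoupt numbers} are $a_n:=\cA_n$, and the \emph{testing numbers} are $t_n:=(\cA+\cT)_n$. We can now state the main result.

\begin{theorem}\label{t:main}
Let $T:L^2(\sigma)\to L^2(\omega;\mathbb C^q)$ be bounded, with a smooth elliptic kernel. For every $\beta>0$ and $n\ge1$,
\begin{equation}\label{e:main}
t_{2n}\lesssim(s_1\cdots s_n)^{1/n},\qquad s_n\lesssim\max_{k\le n}(k/n)^\beta t_k ,
\end{equation}
with constants independent of $\sigma,\omega,T$ and $n$. Moreover $\|T\|\approx t_1$ and $\|T\|_{\rm ess}\approx\lim t_n$. If either of the sequences $(s_n)$, $(t_n)$ satisfies $x_n\le Cx_{2n}$ for all $n$, then $s_n\approx t_n$ for all $n$, with constants depending also on $C$.
\end{theorem}

Nazarov's counterexample (see \cite{NV}) shows that Muckenhoupt conditions alone do not give boundedness. Our second theorem says that they do decide membership in every Schatten class $S_p=\{T:(s_n)\in\ell^p\}$ with $p<\infty$. Put $\beta_K:=\infty$ for a smooth kernel, $\beta_K:=\frac12+\frac\kappa N$ for other Calder\'on--Zygmund kernels, and $\beta_K:=\frac12$ for all remaining kernels.

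\begin{theorem}\label{t:schatten}
Let $K$ be a kernel.
\begin{enumerate}
\item If $\sum a_k/k<\infty$, then there is exactly one compact operator $T$ with kernel $K$, and for $0<\beta<\beta_K$,
\begin{equation}\label{e:jackson}
s_n\lesssim\max_{k\le n}(k/n)^\beta a_k+\sum_{k>n}\frac{a_k}k .
\end{equation}
Consequently $\|T\|_{S_p}\lesssim\|(a_n)\|_{\ell^p}$ for $1/\beta_K<p<\infty$.
\item Let $K$ be smooth and elliptic, and let $0<p<\infty$. Then $K$ is the kernel of an operator $T\in S_p$ if and only if $(a_n)\in\ell^p$, and
\[
\|T\|_{S_p}\approx\|(a_n)\|_{\ell^p}.
\]
\item The conclusion of {\rm(2)} holds for every elliptic Calder\'on--Zygmund kernel when $\max(1,1/\beta_K)<p<\infty$.
\end{enumerate}
\end{theorem}

The case $n=1$ of Theorem \ref{t:main} is a $T1$ theorem without side conditions. We use it as a tool, and we prove it in full because we know no published reference.

\begin{proposition}\label{p:T1}
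If $T$ is bounded and has a smooth kernel, then $\|T\|\lesssim\cA(X)+\cT(X)$.
\end{proposition}

\begin{remark}
Some averaging in \eqref{e:main} is unavoidable. For the Hilbert transform and Lebesgue measure on $[0,1]$ and on $[2,3]$ we have $t_2=0$, while $T$ has infinite rank. The boundedness of $T$ in Theorem \ref{t:main} is only a qualitative assumption; see Section \ref{s:riesz}. We make no claim about common point masses, or about testing for kernels that are merely H\"older continuous.
\end{remark}

Several ideas are borrowed. Counting eigenvalues by disjoint sets goes back to Fefferman and Phong \cite{F}, and annuli were used in this way by Grigor'yan, Netrusov and Yau \cite{GNY}. Piecewise polynomial approximation in the Hilbert--Schmidt norm is the method of Birman and Solomyak \cite{BS}. Our blocks are akin to the well separated pairs of \cite{CK}, and \eqref{e:main} is modelled on the Jackson and Bernstein inequalities of rational approximation \cite{P}. Proposition \ref{p:T1} uses good cubes \cite{NTV}, the surgery of Hyt\"onen and Martikainen \cite{HM}, weighted Alpert projections \cite{RSW}, the scheme for well localized operators \cite{NTV2,BCTW}, and the embedding theorem of Culiuc and Treil \cite{CT}. The main additional steps are the balanced coverings of Lemma \ref{l:chain}, the similarity argument of Proposition \ref{p:lower}, and the induction on dimension in Section \ref{s:induction}.

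Implied constants may depend on $X$, the constants of the kernel, $\Lambda$, $\beta$ and $p$. They never depend on the weights.

\subsection{Extension to degenerate kernels}\label{s:theta}
Let $\Theta(x,y)=\sum_{i=1}^hu_i(x)v_i(y)$, with arbitrary $u_i\in L^2_{\rm loc}(\omega)$ and $v_i\in L^2_{\rm loc}(\sigma)$. Define $\cA$ and $a_n$ using $d\pi=|\Theta|^2\lambda^{-2}d\omega\,d\sigma$.

\begin{theorem}\label{t:theta}
Parts {\rm(1)} and {\rm(3)} of Theorem \ref{t:schatten} remain true for operators with kernel $\Theta K$. The constants depend on $\Theta$ only through $h$.
\end{theorem}

\section{Applications of the Main Theorems}

\subsection{Classical Riesz transforms}\label{s:riesz}
On $\mathbb R^N$ the kernel $(x-y)/|x-y|^{s+1}$, $s>0$, is smooth and elliptic, with $\lambda(x,r)\approx r^s$. Its smooth truncations at $0$ and $\infty$ are smooth kernels with uniform constants. They define bounded operators when $\cA(\mathbb R^N)<\infty$, by \eqref{e:scale} below. So Proposition \ref{p:T1} bounds them by the Muckenhoupt and testing constants. Conversely, if they are uniformly bounded, then any weak limit $T$ has the Riesz kernel, and $\cA(\mathbb R^N)<\infty$ by Lemma \ref{l:nec}. Theorem \ref{t:main} then estimates the singular values of $T$. In particular, for weights without common point masses, it gives the essential norm without the curve assumed in \cite{LSWWW}.

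The numbers $a_n$ depend on the kernel only through $\alpha$ and $\Lambda$, and any larger $\Lambda$ is admissible. Hence Theorem \ref{t:schatten} has the following consequence.

\begin{corollary}
Let $0<p<\infty$. If one smooth elliptic kernel defines an operator in $S_p$ from $L^2(\sigma)$ to $L^2(\omega)$, then so does every smooth kernel with the same $\alpha$. If $p>2$, so does every kernel with the same $\alpha$.
\end{corollary}

Thus the Riesz transform and the positive kernel $|x-y|^{-s}$ have comparable Schatten norms for all pairs of weights. These norms also change by a bounded factor when both weights are moved by a bi-Lipschitz map $\Phi$ of $\mathbb R^N$. Indeed, $K(\Phi x,\Phi y)$ is smooth with respect to the spaces $\cP_m\circ\Phi$.

\subsection{The Szeg\H{o} and Bergman projections}
Let $X$ be a stratified Lie group with its Carnot--Carath\'eodory metric. Let $k$ be $C^\infty$ away from the identity and homogeneous of negative degree. Then $k(y^{-1}x)$ is a smooth kernel, by the Taylor inequality of \cite{FS}; condition \eqref{e:poly} follows by translation and dilation. On the Heisenberg group $\mathbb H^n$ the Cauchy--Szeg\H{o} kernel $c(t+i|z|^2)^{-n-1}$ is elliptic, so Theorems \ref{t:main} and \ref{t:schatten} apply in full.

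They also apply to the Bergman projection of the upper half-plane, for any two locally finite measures on $\mathbb C$ carried by the open half-plane. After $\sigma$ is reflected in the real axis, the kernel becomes $c(z-w)^{-2}$.

\subsection{Single Riesz transforms and commutators}
A single Riesz kernel is not elliptic, but it equals $\Theta K$ with $\Theta=x_j-y_j$ and $K=|x-y|^{-N-1}$. Commuting with a function $b$ multiplies $\Theta$ by $b(x)-b(y)$. So Theorem \ref{t:theta} decides when the kernels of $R_j$ and $[b,R_j]$ define operators in $S_p$, $1<p<\infty$, with no Muckenhoupt assumption on either weight.

\section{Preliminaries on Spaces of Homogeneous Type}

Closed balls in $X$ are compact, and a ball of radius $R$ is covered by $\lesssim(R/r)^N$ balls of radius $r\le R$. With $N_1:=N(1-\alpha)$ we have $\lambda(x,R)\lesssim(R/r)^{N_1}\lambda(x,r)$. Also $\lambda(x,r)\approx\lambda(y,r)$ when $d(x,y)\lesssim r$.

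We use the following facts from \cite{GK}. First, $s_n(T)\le n^{-1/2}\|T\|_{S_2}$. Second, $\sum_{i\le n}|\langle Tf_i,g_i\rangle|\le s_1+\dots+s_n$ for orthonormal systems $(f_i)$, $(g_i)$ (Ky Fan). Third, the sum and the product of the moduli of any $n$ eigenvalues of a matrix are at most the sum and the product of its first $n$ singular values (Weyl).

\subsection{Random dyadic cubes}
We take the following from \cite[Theorems 5.1 and 5.6]{HK}; see also \cite{HM}.

\begin{theorem}\label{t:cubes}
There are constants $\delta\in(0,\frac12)$, $\zeta\in(0,1]$, $c_1,C_1>0$ and a random sequence of Borel partitions $\cD_k$ of $X$, $k\in\mathbb Z$, with the following properties. Each $I\in\cD_k$ lies in a parent $\hat I\in\cD_{k-1}$ and has a centre $z_I$ with
\[
B(z_I,c_1\delta^k)\subset I\subset B_I:=B(z_I,C_1\delta^k)\subset B_{\hat I}.
\]
For all $x,k$ and $\tau>0$, the probability that $B(x,\tau\delta^k)$ meets two cubes of $\cD_k$ is $\lesssim\tau^\zeta$.
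\end{theorem}

Cubes of different generations are regarded as different. For $I\in\cD_k$ we write $l(I):=\delta^k$ and $\lambda(I):=\lambda(z_I,l(I))$, and we put $[J:I]:=l(J)/l(I)$.

\subsection{Almost covering by balls}
The next lemma is a deterministic form of a construction in \cite{HM}.

\begin{lemma}\label{l:balls}
For every $\eta>0$ there is $c>0$ with the following property. If $\nu$ is a probability measure of bounded support and $t>0$, then there are finitely many balls of radii at most $t/2$, at mutual distances at least $ct$, whose union has measure at least $1-\eta$.
\end{lemma}

\begin{proof}
There is $N_0$ such that, for every $s$, the space is covered by $N_0$ families of balls of radius $s$, each family having $10s$-separated centres. Fix an integer $n$, and start with $E=\operatorname{supp}\nu$ and $s=t/4$. One family covers a part of $E$ of measure at least $\nu(E)/N_0$. Keep those of its balls $B(z,s)$ that meet $E$.

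For one of the radii $s'=s(1+i/n)$, $0\le i<n$, the shells $A(z;s',s'+s/n)$ have total measure at most $1/n$. Select the balls $B(z,s')$, delete the balls $B(z,s'+s/n)$ from $E$, and repeat with $s/(10n)$ in place of $s$. Balls selected later are at distance at least $s/(2n)$ from the present ones. After $k$ rounds the uncovered measure is at most $(1-1/N_0)^k+k/n$. Choose $k$ large, and then $n$.
\end{proof}

\subsection{The Muckenhoupt conditions}

\begin{lemma}\label{l:A2}
Assume {\rm(1)} of Definition \ref{d:kernel}, $\Theta=1$ and $\cA(X)\lesssim1$. For every ball $B=B(z,r)$ and every $s>0$,
\begin{gather}
\sigma(B)\omega(B)\lesssim\lambda(z,r)^2,\qquad\int_{X\setminus B}\frac{d\sigma(y)}{\lambda(z,y)^2}\int_{X\setminus B}\frac{d\omega(x)}{\lambda(z,x)^2}\lesssim\frac1{\lambda(z,r)^2},\label{e:A2}\\
\iint_{d(x,y)\ge s}\Big(\frac s{d(x,y)}\Big)^\kappa\frac{|f(y)g(x)|}{\lambda(x,y)}\,d\sigma(y)\,d\omega(x)\lesssim\|f\|_{L^2(\sigma)}\|g\|_{L^2(\omega)}.\label{e:scale}
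\end{gather}
\end{lemma}

\begin{proof}
For the first inequality, restrict both weights to $B$. Given $k\ge0$, cover $B$ by balls $B_i$ of radius $2^{-k-2}r$, centred in $B$, such that the $10B_i$ have bounded overlap. The pairs with $2^{-k}r<d(x,y)\le2^{1-k}r$ have $\omega\times\sigma$ measure at most
\[
\sum_i\omega(B_i)\sigma(10B_i\setminus2B_i)\lesssim2^{-\gamma k}\lambda(z,r)\sum_i\big(\omega(B_i)\sigma(10B_i)\big)^{1/2}\lesssim2^{-\gamma k}\lambda(z,r)\big(\sigma(B)\omega(B)\big)^{1/2}.
\]
The diagonal is a null set, since there are no common point masses. Summing in $k$ gives the claim.

For the second inequality, consider the pairs with $d(y,z)\le d(x,z)$ and $y\in A(z;2^kr,2^{k+1}r)$. They contribute $\lesssim\lambda(z,2^kr)^{-2}$. This follows from the definition of $\cA$ when $d(x,z)\ge2^{k+2}r$, and from the first inequality otherwise. Sum over $k\ge0$ and use symmetry.

Finally, cover $X$ by balls of radius $s$ whose doubles have bounded overlap. The first inequality gives $\iint_{d(x,y)\le s}|f(y)g(x)|\lambda(x,s)^{-1}d\sigma\,d\omega\lesssim\|f\|\|g\|$. Apply this at the scales $2^ks$ and sum to get \eqref{e:scale}.
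\end{proof}

\section{Coverings by Annuli}

In this section we turn the packing information in \eqref{e:pack} into coverings of $X$.

\begin{lemma}\label{l:pierce}
There is an integer $C_0$, depending only on $X$, with the following property. Let $Y\subset X$ be closed, and let $\mathcal F$ be a family of bounded annuli that meet $Y$. Suppose that no $n+1$ of the sets $A\cap Y$, $A\in\mathcal F$, are pairwise disjoint. Then some set $Z\subset Y$ with $|Z|\le C_0n$ meets $4A$ for every $A\in\mathcal F$.
\end{lemma}

Here and below, ``bounded'' means that the outer radius is finite.

\begin{proof}
Suppose first that $\mathcal F$ is finite, and choose $A\in\mathcal F$ with $s:=\diam(A\cap Y)$ minimal. If $s=0$, let $Z_1=A\cap Y$. Otherwise let $Z_1$ be a maximal $s/8$-separated subset of $A\cap Y$ that contains two points at distance at least $s/2$. Then $|Z_1|\le C_0$.

Suppose that $A'=A(z';r',R')\in\mathcal F$ contains a point $x\in A\cap Y$. We claim that $Z_1$ meets $3A'$; this is clear if $s=0$. If $d(x,z')\ge s/4$, then a point of $Z_1$ within $s/8$ of $x$ lies in $2A'$. If $d(x,z')<s/4$, then one of the two distinguished points, say $y$, satisfies $r'<s/4\le d(y,z')<5s/4$. Minimality gives $R'\ge s/2$, so $y\in3A'$.

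Discard all such $A'$ and repeat. The chosen sets $A\cap Y$ are disjoint, so there are at most $n$ rounds. For infinite $\mathcal F$, note that the closure of $3A$ is a compact subset of $4A$, and use the compactness of $(Y\cup\{\infty\})^{C_0n}$.
\end{proof}

A \emph{cell} is an annulus, a punctured ball $A(z;0,R)\setminus\{z\}$, or a point. Dilates of punctured balls are punctured, and the dilates of a point are that point.

\begin{lemma}\label{l:cover}
Fix $\Gamma\ge4$. For every finite nonempty $Z\subset X$ there is a cover $\cU(Z)$ of $X$ by cells such that, with constants depending on $\Gamma$:
\begin{enumerate}
\item each $A\in\cU(Z)$ is either a point of $Z$ or satisfies $\Gamma A\cap Z=\emptyset$;
\item the sets $4A$, $A\in\cU(Z)$, have bounded overlap;
\item an arbitrary cell $A^0$ meets $\lesssim1+|Z\cap2A^0|$ members of $\cU(Z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=100\Gamma$ and $\rho(x)=\dist(x,Z)$. The cover consists of the points of $Z$, together with tubes and balls.

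\emph{Tubes.} For nonempty $S\subset Z$ put $d_S=\diam S$ and $g_S=\dist(S,Z\setminus S)$, with $g_Z=\infty$. Call $S$ a \emph{cluster} if $g_S>L^2d_S$. Any two clusters are nested or disjoint. For a cluster $S$, pick $z_S\in S$ and define the tube
\[
A_S:=A(z_S;Ld_S,g_S/L)\setminus\{z_S\}.
\]
Then $\Gamma A_S$ misses $Z$. For $x\in4A_S$ the triangle inequality gives
\begin{equation}\label{e:tube}
S=Z\cap B(x,2\rho(x))=Z\cap B(x,50\rho(x)).
\end{equation}
Hence the sets $4A_S$ are disjoint.

\emph{Balls.} Let $G$ be the complement of $Z$ and the tubes. Take a maximal set of points $x_i\in G$ for which the balls $B(x_i,\rho(x_i)/3L)$ are disjoint. The balls $B_i:=B(x_i,\rho(x_i)/L)$ cover $G$. Since $\rho$ is $1$-Lipschitz, they satisfy (1) and (2).

To count them, enumerate $Z$ so that each point $w$ is as far as possible from its predecessors. Let $r_w$ be that distance, with $r_w=\infty$ for the first point. Then $d(w,w')\ge\min(r_w,r_{w'})$ for $w\neq w'$, and every point of $Z$ is at distance less than $s$ from $\{w:r_w\ge s\}$.

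Let $z\in Z$ be nearest to $x_i$, and put $\rho=\rho(x_i)$. Some $z'\in Z$ satisfies $\rho/4L\le s:=d(z,z')\le4L\rho$. Otherwise $Z\cap B(z,\rho/4L)$ would be a cluster whose tube contains $x_i$. Approximate $z$ and $z'$ within $s/3$ by points with $r_w\ge s/3$. These two points are distinct, so one of them has $r_w\le2s$. We \emph{charge} $B_i$ to this point $w$. Then
\begin{equation}\label{e:charge}
d(x,w)\lesssim\rho(x)\approx r_w\qquad(x\in B_i).
\end{equation}
By doubling, each $w$ is charged boundedly many times.

\emph{Proof of {\rm(3)}.} If $A^0$ is a point, use (2). Otherwise let $A^0$ have centre $z$ and radii $r,R$, and let $Z_0$ be the part of $Z$ in the hole of $2A^0$. For each tube or ball meeting $A^0$, fix a common point $x$. The double of the tube or ball contains $B(x,c\rho(x))$. Fix a small $\eta$. By (2) and doubling, only boundedly many of them satisfy
\[
\rho(x)\ge\eta R,\qquad\text{or}\qquad d(x,z)\le r/\eta^2\ \text{ and }\ \rho(x)\ge\eta\,d(x,z).
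\]

Consider one of the others. Its cluster $S$, or its charged point $w$, lies within $C\rho(x)<R$ of $x$, and hence in $Z_0\cup(Z\cap2A^0)$. If it meets $Z_0$, then $C\rho(x)\ge d(x,z)/2$. Therefore $d(x,z)>r/\eta^2$, and $\diam Z_0\le r<\eta\rho(x)$. For a tube this gives $S\supset Z_0$, by \eqref{e:tube}. For a ball it gives $r_w>\diam Z_0$, by \eqref{e:charge}, and at most one point of $Z_0$ has this property.

So the remaining balls are charged to at most $1+|Z\cap2A^0|$ points. After $Z_0$ is collapsed to a point, the remaining clusters are nested or disjoint subsets of a set of that size, and so there are at most twice that many.
\end{proof}

\begin{lemma}\label{l:chain}
Let $\varphi\ge0$ be a monotone set function that vanishes on points and is continuous along increasing sequences. For each $J$ there are covers $\cU_0=\{X\},\cU_1,\dots,\cU_J$ of $X$ by cells such that, uniformly in $J$:
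\begin{enumerate}
\item $|\cU_j|\lesssim2^j$, and the sets $4A$, $A\in\cU_j$, have bounded overlap;
\item $\varphi(2A)\le\varphi_{2^j}$ for $A\in\cU_j$;
\item each cell of $\cU_j$ meets boundedly many cells of $\cU_{j-1}$ and of $\cU_{j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the bounded annuli $A$ with $\varphi(A)>\varphi_{2^j}$. No $2^j$ of them have disjoint $\Lambda$-dilates. Lemma \ref{l:pierce} with $Y=X$ gives a set $Z_j^0$ that meets $4\Lambda A$ for all of them. Taking unions, we may assume that the $Z_j^0$ are nonempty and increasing, with $|Z_j^0|\le3C_02^j$.

Put $Z_J=Z_J^0$ and proceed downwards. Given $Z_{j+1}$, apply Lemma \ref{l:pierce} with $Y=Z_{j+1}$ to the bounded annuli that contain at least $4C_0$ points of $Y$. We get $Z_j'\subset Z_{j+1}$ with $|Z_j'|\le|Z_{j+1}|/4$. Let $Z_j=Z_j^0\cup Z_j'$. Then $Z_j\subset Z_{j+1}$, and $|Z_j|\le6C_02^j$ by induction.

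For $j\ge1$ let $\cU_j=\cU(Z_j)$, with $\Gamma=8\Lambda$. Lemma \ref{l:cover} gives (1). If $A\in\cU_j$ is not a point, then $2A$ is an increasing union of bounded annuli whose $4\Lambda$-dilates miss $Z_j$. This gives (2), and also $|2A\cap Z_{j+1}|<4C_0$. Finally, $|2A'\cap Z_j|\le1$ for $A'\in\cU_{j+1}$. Hence (3) follows from Lemma \ref{l:cover}(3).
\end{proof}

\section{Main Decomposition and the Upper Estimates}

In this section the kernel is $\Theta K$, with $\pi$ and $\cA$ as in Section \ref{s:theta}. We use \eqref{e:taylor} with $m=0$ for a general kernel and with $m=\kappa$ for a Calder\'on--Zygmund kernel; in these two cases $\cP_m$ consists of the constants. For a smooth kernel we take $m$ as large as needed. Thus we may assume $\beta<\frac12+\frac mN$.

\begin{lemma}\label{l:block}
Let $A$ be a cell, $E\subset A$ and $F\subset X\setminus2A$. Then $\pi(E\times F)\le2\cA(E\cup F)^2$. The integral operator $W$ with kernel $1_{E\times F}\Theta K$ satisfies $\|W\|_{S_2}\lesssim\pi(E\times F)^{1/2}$. For each $k\ge1$ there is an operator $W_k$ of rank $\lesssim k$, with kernel supported in $E\times F$, such that
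\[
\|W-W_k\|_{S_2}\lesssim k^{-m/N}\pi(E\times F)^{1/2}.
\]
If $K$ is smooth, then $\|W\|_{S_1}\lesssim\pi(E\times F)^{1/2}$.
\end{lemma}

\begin{proof}
Split $F$ into the part beyond $2A$ and the part in its hole. In either case one of the two sets lies in a ball $B$ and the other lies outside $2B$, or else one of them is a point. The first two claims follow from the definitions, by monotone convergence in the case of a point. In that case $W$ has bounded rank.

By symmetry, suppose that $E\subset B=B(z,R)$ and $F\cap2B=\emptyset$. Partition $E$ into $\lesssim k$ sets $E_l$ of diameter at most $k^{-1/N}R/10$. For $y\in F$, \eqref{e:taylor} approximates $K(x,y)$ on $E_l$ by an element of $\cP_m$, with error $\lesssim k^{-m/N}/\lambda(x,y)$. Let $W_k$ be $W$ followed by the componentwise orthogonal projection onto the span of the functions $1_{E_l}u_ip$, $p\in\cP_m$. Estimating for each $y$ and integrating gives the bound.

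It follows that $s_k(W)\lesssim k^{-1/2-m/N}\pi(E\times F)^{1/2}$, which is summable when $m=N$.
\end{proof}

Let $\varphi\ge\cA$ be as in Lemma \ref{l:chain}, with $\varphi(X)<\infty$. For each $j$, choose a Borel partition of $X$ into sets $E_A\subset A$, $A\in\cU_j$, and define the near set
\[
\Omega_j:=\bigcup_{A\in\cU_j}E_A\times2A .
\]
Let $G_j$ be the integral operator with kernel $(1_{\Omega_j}-1_{\Omega_{j+1}})\Theta K$. Then $F_J:=\sum_{j<J}G_j$ has kernel $(1-1_{\Omega_J})\Theta K$.

\begin{proposition}\label{p:far}
Uniformly in $J$,
\[
s_n(F_J)\lesssim\max_{k\le n}(k/n)^\beta\varphi_k+\sum_{n<k\le2^J}\frac{\varphi_k}k .
\]
\end{proposition}

\begin{proof}
The operator $G_j$ is a signed sum of the blocks supported on the disjoint sets
\[
(E_A\cap E_{A'})\times(2A\setminus2A'),\qquad(E_A\cap E_{A'})\times(2A'\setminus2A),
\]
where $A\in\cU_j$ meets $A'\in\cU_{j+1}$. There are $\lesssim2^j$ such sets. Each lies in $2A\times2A$ or in $2A'\times2A'$. By Lemma \ref{l:block}, applied with the other cell, each has $\pi$-measure at most $2\varphi_{2^j}^2$.

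By Lemma \ref{l:chain}(1) and (3), the first factors have bounded overlap, and so do the second factors. Hence
\begin{equation}\label{e:Gj}
\|G_j\|\lesssim\varphi_{2^j}.
\end{equation}
Kernels with disjoint supports are orthogonal in $S_2$. So for each $k\ge1$, Lemma \ref{l:block} approximates $G_j$ by an operator of rank $\lesssim2^jk$, with Hilbert--Schmidt error $\lesssim2^{j/2}k^{-m/N}\varphi_{2^j}$.

Choose $\vartheta\in(0,1)$ with $\frac12+\frac{\vartheta m}N>\beta$. Given $l\ge0$, take $k=2^{\vartheta(l-j)}$ for $j<\min(l,J)$. The total rank is $\lesssim2^l$, and the total error is $\lesssim2^{l/2}\max_{j\le l}2^{-\beta(l-j)}\varphi_{2^j}$. Using \eqref{e:Gj} for $j\ge l$, we obtain
\[
s_{C2^l}(F_J)\lesssim\max_{j\le l}2^{-\beta(l-j)}\varphi_{2^j}+\sum_{l\le j<J}\varphi_{2^j}.
\]
For $n\ge C$, take the largest $l$ with $C2^l\le n$ and use that $\varphi_k$ is nonincreasing. For $n<C$, use \eqref{e:Gj} alone.
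\end{proof}

\begin{corollary}\label{c:local}
Let $T$ be bounded with kernel $\Theta K$, and let $\nu(E):=\cA(E)+\|T_E\|$. Then $s_n(T)\lesssim\max_{k\le n}(k/n)^\beta\nu_k$ for $0<\beta<\beta_K$.
\end{corollary}

\begin{proof}
We may assume $\nu(X)<\infty$. The function $\nu$ vanishes on points because there are no common point masses. Take $\varphi=\nu$ and $2^J\le n<2^{J+1}$. Each set $E_A\times(X\setminus2A)$ is an increasing union of products of bounded sets at positive distance. Hence
\[
T-F_J=\sum_{A\in\cU_J}1_{E_A}T1_{2A}.
\]
By bounded overlap, this operator has norm $\lesssim\nu_{2^J}$. Now apply Proposition \ref{p:far}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:schatten}{\rm(1)}, for the kernel $\Theta K$]
Take $\varphi=\cA$. The operators $F_J$ are uniformly bounded, so a subsequence converges weakly to some $T$. Singular values are lower semicontinuous under weak convergence, so \eqref{e:jackson} holds. Since $a_k\to0$, the operator $T$ is compact.

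To identify its kernel, let $B$ be a ball of radius $\varepsilon$ and let $F\subset X\setminus4B$ be bounded. Suppose that $A\in\cU_J$ and that $2A$ meets both $B$ and $F$. Then $2A$ contains a point $x\in B\cup F$ at distance at least $\varepsilon$ from the centre of $A$, and $4A\supset B(x,\varepsilon/2)$. By bounded overlap, the number of such $A$ is bounded independently of $J$. Therefore
\[
\pi\big((B\times F)\cap\Omega_J\big)\le C(B,F)\,a_{2^J}^2\to0,
\]
and $T$ has kernel $\Theta K$.

For uniqueness, let $D$ be compact with kernel zero. By inner regularity, $1_ED1_{E'}=0$ for disjoint Borel sets $E,E'$. So $\|D\|=\sup_E\|1_ED1_E\|$, where $E$ runs over any countable Borel partition. For an operator of rank one this supremum tends to zero with the mesh of the partition, because the diagonal is $\omega\times\sigma$ null. The same then holds for compact operators, and $D=0$.

Finally, $\sum x_n^p\approx\sum2^jx_{2^j}^p$ for nonincreasing sequences. If $\beta>1/p$, then \eqref{e:jackson} bounds $2^{j/p}s_{2^j}$ by the convolution of $2^{j/p}a_{2^j}$ with an exponentially decaying sequence. This gives the $S_p$ bound.
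\end{proof}

\section{The Lower Estimates}

\begin{lemma}\label{l:nec}
If $K$ is an elliptic Calder\'on--Zygmund kernel and $T$ has kernel $\Theta K$, then $\cA(E)\lesssim\|T_E\|$.
\end{lemma}

\begin{proof}
Restricting the weights, we may take $E=X$. Split a ball $B$ of radius $r$ into $\lesssim\varepsilon^{-N}$ sets $B'$ of diameter at most $\varepsilon r$. Let $x'\in B'$, let $F\subset X\setminus2B$ be bounded, and put $W=1_{B'}T1_F$. On $B'\times F$ we have
\[
|K(x,y)-K(x',y)|\lesssim\varepsilon^\kappa|K(x,y)|,
\]
and the kernel $\Theta(x,y)K(x',y)$ has rank at most $hq$. Hence $\|W\|_{S_2}\lesssim\|W\|+\varepsilon^\kappa\|W\|_{S_2}$. For small $\varepsilon$ this gives $\pi(B'\times F)\lesssim\|T\|^2$. Sum over $B'$ and let $F$ increase. The other half of $\cA$ is symmetric.
\end{proof}

By Ky Fan's inequality, $a_n\lesssim(s_1+\dots+s_n)/n$. Hardy's inequality then gives $\|(a_n)\|_{\ell^p}\lesssim\|T\|_{S_p}$ for $p>1$. This completes the proofs of Theorem \ref{t:schatten}(3) and Theorem \ref{t:theta}.

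For $p\le1$ we need a geometric mean. The difficulty is that different annuli may interact far more strongly than an annulus does with itself. We remove these interactions by a diagonal similarity, which changes singular values but preserves eigenvalues. From now on $\Theta=1$ and $K$ is smooth.

\begin{proposition}\label{p:lower}
Let $K$ be smooth and elliptic, and let $\Lambda$ be large. If $\Lambda A_1,\dots,\Lambda A_{2n}$ are disjoint, then $\min_j\|T_{A_j}\|\le4(s_1\cdots s_n)^{1/n}$.
\end{proposition}

\begin{proof}
By exhaustion we may assume that the $A_j=A(z_j;r_j,R_j)$ are bounded. We may also assume that $T_{A_j}\ne0$. Choose unit vectors $f_j,g_j$, supported in $A_j$, with $\tau_j:=\langle Tf_j,g_j\rangle\ge\frac12\|T_{A_j}\|$. For numbers $c_j>0$ to be chosen, put
\[
M_{ij}:=\frac{c_j}{c_i}\,\frac{\langle Tf_j,g_i\rangle}{\sqrt{\tau_i\tau_j}},\qquad\sigma_j:=\frac{c_j^2}{\tau_j}1_{A_j}\sigma,\qquad\omega_j:=\frac1{c_j^2\tau_j}1_{A_j}\omega .
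\]
Then $M_{jj}=1$. For $i\ne j$, the entry $M_{ij}$ is the pairing of $K$ with a unit vector of $L^2(\sigma_j)$ and a unit vector of $L^2(\omega_i)$. By Lemma \ref{l:nec}, each pair $(\sigma_j,\omega_j)$ has Muckenhoupt constant $\lesssim1$. We shall choose the $c_j$ so that
\begin{equation}\label{e:trace}
\|M-\mathrm{Id}\|_{S_1}\lesssim\Lambda^{-\gamma/2}n .
\end{equation}

This suffices. For large $\Lambda$ the left side is at most $n/2$. By Weyl's additive inequality, at least $n$ eigenvalues of $M$ then have modulus at least $\frac12$. The eigenvalues do not depend on the $c_j$, and for $c_j\equiv1$ we have $s_k(M)\le s_k/\min\tau_j$. Weyl's multiplicative inequality gives $\min\tau_j\le2(s_1\cdots s_n)^{1/n}$.

\emph{Step 1: the annuli form a forest.} Write $j\prec i$ if $d(z_i,z_j)+\Lambda R_j\le r_i/4$. This is a strict partial order. We claim that
\begin{equation}\label{e:apart}
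d(z_i,z_j)\ge\tfrac12\Lambda\max(R_i,R_j)\qquad\text{for incomparable }i\neq j.
\end{equation}
Suppose that $R_j\le R_i$ and $d(z_i,z_j)<\Lambda R_i/2$. By Definition \ref{d:kernel}(1), there is $c>0$ such that every annulus $A(z;cs,s)$ is nonempty. Take a point of $A(z_j;cs,s)$ for $s=R_j$, and another for $s=\Lambda R_j/2$. Both points lie in $\Lambda A_j\cap B(z_i,\Lambda R_i)$, and hence in the hole $B(z_i,r_i/\Lambda)$. Thus $d(z_i,z_j)+\Lambda R_j\lesssim r_i/\Lambda$, and $j\prec i$. This proves \eqref{e:apart}.

By \eqref{e:apart}, two elements above a common element are comparable. So the order is a forest, whose roots we regard as siblings.

\emph{Step 2: choice of the $c_j$.} Put $L_j=\lambda(z_j,R_j)$, $S_j=\sigma_j(X)$, $W_j=\omega_j(X)$ and $x_j=(S_j/W_j)^{1/2}$. If $j$ has descendants, then $r_j>0$, and we also put
\[
\ell_j=\lambda(z_j,r_j),\qquad S_j'=\int\frac{d\sigma_j}{\lambda(z_j,\cdot)^2},\qquad W_j'=\int\frac{d\omega_j}{\lambda(z_j,\cdot)^2},\qquad y_j=(S_j'/W_j')^{1/2}.
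\]
By \eqref{e:A2},
\begin{equation}\label{e:mass}
S_j\lesssim L_jx_j,\qquad W_j\lesssim L_j/x_j,\qquad S_j'\lesssim y_j/\ell_j,\qquad W_j'\lesssim1/(y_j\ell_j).
\end{equation}
The ratios $S_j'/S_j$ and $W_j'/W_j$ lie in $[L_j^{-2},\ell_j^{-2}]$. Hence $\ell_jy_j^{\pm1}\le L_jx_j^{\pm1}$.

The number $x_j$ is proportional to $c_j^2$. Working down from the roots, choose $c_j$ so that $x_j=1$ if $j$ is a root, and $x_j=y_i$ if $i$ is the parent of $j$. In the latter case $L_j\le\eta\ell_i$, where $\eta=C\Lambda^{-\gamma}\le\frac12$. So if $j$ is $k\ge1$ generations below $i$, then
\begin{equation}\label{e:decay}
L_jx_j^{\pm1}\le\eta^k\ell_iy_i^{\pm1}\le\eta^kL_ix_i^{\pm1}.
\end{equation}

\emph{Step 3: comparable indices.} If $j$ is $k$ generations below $i$, then $A_j\subset B(z_i,r_i/4)$. By \eqref{e:mass} and \eqref{e:decay},
\[
|M_{ij}|^2+|M_{ji}|^2\lesssim W_i'S_j+W_jS_i'\lesssim\eta^k .
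\]
Each $j$ has at most one such $i$ for each $k$. So the moduli of these entries have sum $\lesssim\eta^{1/2}n$.

\emph{Step 4: incomparable indices.} Such a pair lies weakly below a unique pair of distinct siblings. Let $n_i=\sum_{j\preceq i}\eta^{k(j,i)}$, where $k(j,i)$ is the number of generations between $j$ and $i$. Then $\sum_in_i\le4n$. The measures $\sum_{j\preceq i}\sigma_j$ and $\sum_{j\preceq i}\omega_j$ live in $B(z_i,R_i)$. By \eqref{e:mass} and \eqref{e:decay}, their masses are $\lesssim n_iL_ix_i$ and $\lesssim n_iL_i/x_i$.

Fix a dyadic system and a family of siblings. Note that $x_i$ is constant on the family. For a cube $Q$, let $\mathcal R_Q$ be the set of siblings with $z_i\in Q$, and let $\mathcal C_Q$ be the set of those with $z_j\in8B_{\hat Q}\setminus8B_Q$. The products $\mathcal R_Q\times\mathcal C_Q$ partition the ordered pairs of distinct siblings.

Suppose that $\mathcal R_Q\times\mathcal C_Q$ is nonempty. By \eqref{e:apart}, $R_i\lesssim l(Q)/\Lambda$ for all $i\in\mathcal R_Q\cup\mathcal C_Q$. Consider the block of $M$ with rows weakly below $\mathcal R_Q$ and columns weakly below $\mathcal C_Q$. It is a compression of the operator with kernel $K$ between the corresponding sums of the $\sigma_j$ and of the $\omega_i$. These sums live outside $4B_Q$ and inside $2B_Q$, respectively. By Lemma \ref{l:block}, the trace norm of the block is
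\[
\lesssim\frac1{\lambda(Q)}\Big(\sum_{i\in\mathcal R_Q}n_iL_i\Big)^{1/2}\Big(\sum_{j\in\mathcal C_Q}n_jL_j\Big)^{1/2}\lesssim\sum_{i\in\mathcal R_Q\cup\mathcal C_Q}n_i\Big(\frac{R_i}{l(Q)}\Big)^\gamma .
\]
Each $i$ occurs for boundedly many $Q$ in each generation, and only when $l(Q)\gtrsim\Lambda R_i$. The sum over all $Q$ and all families is therefore $\lesssim\Lambda^{-\gamma}n$. Together with Step 3, this proves \eqref{e:trace}.
\end{proof}

Since $\cA(E)+\cT(E)\lesssim\|T_E\|$, we conclude that
\begin{equation}\label{e:lower}
a_{2n}\le t_{2n}\lesssim(s_1\cdots s_n)^{1/n},\qquad a_1\le t_1\lesssim s_1 .
\end{equation}
Carleman's inequality, applied to $(s_n^p)$, now gives $\|(a_n)\|_{\ell^p}\lesssim\|T\|_{S_p}$ for all $p>0$. This completes the proof of Theorem \ref{t:schatten}.

\section{Stopping Cubes and the Paraproduct Estimate}\label{s:tree}

It remains to replace the local norms in Corollary \ref{c:local} by testing constants. This section proves the dyadic estimate that we use in place of the pivotal condition.

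Let $\cD,\cD'$ be dyadic systems, and fix $I_0\in\cD$ and a last generation. The letters $I,L,Q,R,F$ denote cubes in the resulting finite tree of subcubes of $I_0$. We assume $\sigma(I)\omega(I)\lesssim\lambda(I)^2$. With $\theta(I):=\sigma(I)/\lambda(I)$, this reads $\theta(I)^2\omega(I)\lesssim\sigma(I)$. Put $m=N_1+2$ and $\kappa_0=\kappa/4$. Let $\cP$ be a finite dimensional space that contains the constants and satisfies \eqref{e:poly}.

Let $\cJ\subset\cD'$ be finite, let $r\ge1$, and put
\[
\cJ(I):=\{J\in\cJ:B_J\subset I,\ [J:I]\le\delta^r\}.
\]
Each $J\in\cJ$ carries a finite dimensional Hilbert space $H_J$ and a linear map $D_J$ from bounded Borel functions on $B_J$ to $H_J$. Write
\[
\cH_I:=\bigoplus_{J\in\cJ(I)}H_J,\qquad\bD_Iu:=(D_Ju)_{J\in\cJ(I)},\qquad\osc_J:=\osc_{B_J}.
\]
A \emph{system} consists of the maps $D_J$, vectors $\Psi_I\in\cH_I$, and functions $q_I$ for $I\ne I_0$, with the following properties.
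\begin{enumerate}
\item[(S1)] $\|D_Ju\|\lesssim\omega(J)^{1/2}\osc_Ju$.
\item[(S2)] The component of $\Psi_{\hat I}$ in $\cH_I$ is $\bD_Iq_I$.
\item[(S3)] For $J\in\cJ(I)$ we have $\osc_Jq_I\lesssim[J:I]^{\kappa_0}\theta(\hat I)$. For each $L\subset I$ there is $p\in\cP$ such that
\[
\osc_J(q_I-p)\lesssim[L:I]^m[J:L]^{\kappa_0}\theta(\hat I)\qquad(J\in\cJ(L)).
\]
\item[(S4)] The vectors $\Phi_I:=\sum_{L\subset I}\Psi_L$ satisfy $\|\Phi_I\|^2\lesssim\sigma(I)$.
\end{enumerate}

For $f\in L^2(\sigma)$, let $c_I$ be its average over $I$, with $c_I=0$ if $\sigma(I)=0$. Put $d_I=c_I-c_{\hat I}$ and $d_{I_0}=c_{I_0}$. Let $f_I=\sum_{\hat L=I}d_L1_L$ be the Haar difference at $I$. Define
\[
S_Qf:=\sum_{I\subset Q}c_I\Psi_I,\qquad Sf:=S_{I_0}f=\sum_Id_I\Phi_I .
\]

\begin{proposition}\label{p:tree}
For every system, $\|Sf\|\lesssim\|f\|_{L^2(\sigma)}$. The constant depends only on $\dim\cP$ and the constants in the hypotheses.
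\end{proposition}

Let $\mathfrak D$ be the best constant, necessarily finite, in
\[
|\langle S_Qf,\bD_Qp\rangle|\le\mathfrak D\,\|f1_Q\|\,\|\bD_Qp\|\qquad(Q\subset I_0,\ p\in\cP).
\]
We first prove
\begin{equation}\label{e:step1}
\|S\|\lesssim1+\mathfrak D,
\end{equation}
and then bound $\mathfrak D$.

Let $P_I$ and $P_I^\perp$ be the orthogonal projections onto $\bD_I\cP$ and $\cH_I\ominus\bD_I\cP$. The operators $\Delta_I:=P_I^\perp-\sum_{\hat L=I}P_L^\perp$ are mutually orthogonal projections, and $P_I^\perp=\sum_{L\subset I}\Delta_L$. For $g\in\cH_{I_0}$ we therefore have
\begin{equation}\label{e:split}
\langle Sf,g\rangle=\sum_Id_I\langle\Phi_I,P_Ig\rangle+\sum_L\langle\Delta_LV_L,g\rangle,\qquad V_L:=\sum_{I\supset L}d_I\Phi_I .
\end{equation}

\subsection{The polynomial term}
Consider the first sum in \eqref{e:split}. The term $I=I_0$ is $\lesssim\|f\|\|g\|$, by (S4). If $\hat L=I$, then $P_Lg$ is the component of $\Delta_Ig+P_Ig$ in $\cH_L$. So the other terms add up to $\sum_I\langle Sf_I,\Delta_Ig+P_Ig\rangle$. By (S4), $\|Sf_I\|\lesssim\|f_I\|$, which takes care of $\Delta_Ig$.

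Let $b_I(p)$ be the supremum of $|\langle S\phi,\bD_Ip\rangle|^2$ over Haar differences $\phi$ at $I$ of norm at most one. This is a nonnegative quadratic form on $\cP$. Since $S\phi\in\cH_I$, the definition of $\mathfrak D$ gives
\[
\mathbf b_Q(p):=\sum_{I\subset Q}b_I(p)\le\mathfrak D^2\|\bD_Qp\|^2 .
\]
Write $P_Ig=\bD_Ip_I$. It is enough to show that
\begin{equation}\label{e:CT}
\sum_Ib_I(p_I)\lesssim\mathfrak D^2\|g\|^2 .
\end{equation}

This is the embedding theorem of \cite{CT}, and we include a short version of its proof. Rescale the forms so that $\mathfrak D=1$. For $s\ge0$, let $p_I(s)$ minimize $\|g-\bD_Ip\|_{\cH_I}^2+s\,\mathbf b_I(p)$, and let $e_I$ be the minimum. Clearly
\[
e_I\ge s\,b_I(p_I(s))+\sum_{\hat L=I}e_L,\qquad\text{so}\qquad s\sum_Ib_I(p_I(s))\le\|g\|^2 .
\]
On $\cP/\ker\bD_I$, normed by $\|\bD_Ip\|$, the form $\mathbf b_I$ is an operator between $0$ and $1$, and $p_I(s)=(1+s\mathbf b_I)^{-1}p_I$. Thus $\det(1+s\mathbf b_I)\,p_I(s)$ is a polynomial in $s$ of degree less than $\dim\cP$. By Lagrange interpolation, $p_I$ is a combination of $p_I(1),\dots,p_I(\dim\cP)$ with bounded coefficients. This proves \eqref{e:CT}.

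\subsection{The paraproduct terms}
To finish the proof of \eqref{e:step1}, we show that $\sum_L\|\Delta_LV_L\|^2\lesssim\|f\|^2$. By (S1)--(S3), $\|P_L^\perp\Psi_I\|\lesssim[L:I]^m\theta(I)\omega(L)^{1/2}$ for $I\supsetneq L$. Hence, for any numbers $x_I$,
\begin{equation}\label{e:err}
\Big\|P_L^\perp\sum_{I\supsetneq L}x_I\Psi_I\Big\|^2\lesssim\sum_{I\supsetneq L}|x_I|^2w(L,I),\qquad w(L,I):=[L:I]^{2m-1}\theta(I)^2\omega(L).
\end{equation}

Let $L^*$ be the smallest cube $I\supset L$ at which $\sigma(I)/l(I)^{2N_1+1}$ is maximal. Then $I^*=L^*$ whenever $L\subset I\subset L^*$. Let $R=R^*$. If $I\supsetneq R$, then
\begin{equation}\label{e:above}
\sum_{L\subset R}w(L,I)\lesssim[R:I]^{2m-1}\sigma(I)\le[R:I]\,\sigma(R).
\end{equation}
If $I^*=R$, then $\sigma(I)\le[I:R]^{2N_1+1}\sigma(R)$ and $\lambda(I)\gtrsim[I:R]^{N_1}\lambda(R)$. The $A_2$ condition on $R$ gives
\begin{equation}\label{e:below}
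\sum_{L\subset I}w(L,I)\lesssim\theta(I)^2\omega(I)\lesssim[I:R]\,\sigma(I).
\end{equation}
With $R=L^*$, the component of $V_L$ in $\cH_L$ is that of
\[
c_R\Phi_{I_0}+(c_L-c_R)\Phi_L+\sum_{I\supsetneq L}(c_I-c_R)\Psi_I .
\]
We estimate the three terms in turn.

For the first, (S4), \eqref{e:err} and \eqref{e:above} give $\|P_R^\perp\Phi_{I_0}\|^2\lesssim\sigma(R)$ whenever $R=R^*$. Summing over the maximal such $R$ in a cube $F$, we get
\[
\sum_{L:\,L^*\subset F}\|\Delta_L\Phi_{I_0}\|^2\lesssim\sigma(F).
\]
The dyadic Carleson embedding theorem yields $\sum_L|c_{L^*}|^2\|\Delta_L\Phi_{I_0}\|^2\lesssim\|f\|^2$.

For the second, fix $R$ and let $F^*=R$. For $L\subset F$ we have $\Phi_L=\Phi_F-\sum_{L\subsetneq I\subset F}\Psi_I$ in $\cH_L$. By \eqref{e:err} and \eqref{e:below},
\[
\sum_{L\subset F,\ L^*=R}\|\Delta_L\Phi_L\|^2\lesssim\|\Phi_F\|^2+\sum_{I\subset F}[I:R]\,\sigma(I)\lesssim\sigma(F).
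\]
If $L^*=R$ and $\sigma(L)>0$, then $c_L-c_R$ is the average over $L$ of $f^R:=\sum_{I^*=R}f_I$. So Carleson embedding bounds the contribution of these $L$ by $C\|f^R\|^2$, and $\sum_R\|f^R\|^2\le\|f\|^2$.

For the third, \eqref{e:err}--\eqref{e:below} and the orthogonality of Haar differences give the bound
\[
C\sum_{I\subset F}[I:F]\,\sigma(I)\,|c_I-c_F|^2\lesssim\sum_{k\ge1}k\delta^k\|f\|^2,
\]
where the first sum is over all nested pairs. This proves \eqref{e:step1}.

\subsection{Induction on the dimension}\label{s:induction}
Let $W\subset\cP$ be a subspace that contains the constants and is annihilated by every $D_J$. By (S1), the constants form such a subspace. We prove Proposition \ref{p:tree} by induction on the codimension of $W$, for all values of the constants in (S1)--(S4). If $W=\cP$, then $\mathfrak D=0$ and \eqref{e:step1} applies.

Otherwise fix $Q$ and $p\in\cP\setminus W$. Put $|p|_I:=\min_{w\in W}\osc_{B_I}(p-w)$, and define $|p|_J$ in the same way. These numbers are positive and satisfy the inequalities \eqref{e:poly}. Let
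\[
\rho_I:=\frac{\|\bD_Ip\|^2}{\omega(I)|p|_I^2},\qquad\epsilon:=\frac{\kappa_0}{2\kappa'},
\]
with $\rho_I=0$ if $\omega(I)=0$. By (S1) and \eqref{e:poly}, $\rho_I\lesssim1$. We claim that
\begin{equation}\label{e:rho}
\sum_{I\subset Q}\rho_I^\epsilon\|\bD_Ip\|^2\le C_2\|\bD_Qp\|^2 .
\end{equation}
Consider the class of cubes $I\subset Q$ with $2^{-j-1}<\rho_I\le2^{-j}$, and let $R$ be a maximal one. The sum of $\|\bD_Ip\|^2$ over the members of the class inside $R$ is at most
\[
2^{-j}\sum_{I\subset R}\omega(I)|p|_I^2\lesssim2^{-j}\omega(R)|p|_R^2\le2\|\bD_Rp\|^2 .
\]
Sum over the disjoint cubes $R$, multiply by $2^{-j\epsilon}$, and sum over $j$. This gives \eqref{e:rho}.

The \emph{stopping cubes} $Q_i$ are the maximal $I\subset Q$ with $\sum_{I\subset F\subset Q}\rho_F^\epsilon>4C_2$. By \eqref{e:rho},
\begin{equation}\label{e:quarter}
\sum_i\|\bD_{Q_i}p\|^2\le\tfrac14\|\bD_Qp\|^2 .
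\end{equation}
The \emph{corona} $\mathcal C$ consists of the subcubes of $Q$ that lie in no $Q_i$. It satisfies
\begin{equation}\label{e:corona}
\sum_{I\in\mathcal C}\rho_I^\epsilon1_I\le4C_2 .
\end{equation}

On the corona we can remove the direction $p$. By the Hahn--Banach theorem, there are linear functionals $\chi_J$ with $\chi_J(W)=0$, $\chi_J(p)=1$ and $|\chi_J(u)|\le\osc_Ju/|p|_J$. The maps
\[
D_J'u:=D_Ju-\chi_J(u)D_Jp
\]
satisfy (S1) and annihilate $W+\mathbb Cp$. Let $\xi_I\in\cH_I$ have the components $\chi_J(q_L)D_Jp$ for $\hat L=I$ and $J\in\cJ(L)$, and no others. The part of $\xi_I$ with $[J:I]=\delta^k$ has squared norm
\[
\lesssim\delta^{2\kappa_0k}\theta(I)^2\sum_J\frac{\|D_Jp\|^2}{|p|_J^2}\lesssim\delta^{2\kappa_0k}\theta(I)^2\omega(I)\min(1,\delta^{-2\kappa'k}\rho_I)\lesssim\delta^{\kappa_0k}\sigma(I)\rho_I^\epsilon .
\]
For fixed $k$, these parts are orthogonal as $I$ varies. Hence
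\begin{equation}\label{e:xi}
\Big\|\sum_{I\in\mathcal C}x_I\xi_I\Big\|^2\lesssim\sum_{I\in\mathcal C}|x_I|^2\sigma(I)\rho_I^\epsilon .
\end{equation}

Put $\Psi_I'=\Psi_I-\xi_I$ for $I\in\mathcal C$ and $q_L'=q_L$ for $\hat L\in\mathcal C$, and let all other $\Psi_I'$ and $q_L'$ be zero. Together with the maps $D_J'$, these satisfy (S1)--(S3). For $F\in\mathcal C$ we have
\[
\sum_{I\in\mathcal C,\ I\subset F}\Psi_I=\Phi_F-\sum_{Q_i\subset F}\Phi_{Q_i},
\]
and the $\Phi_{Q_i}$ are orthogonal. With \eqref{e:corona} and \eqref{e:xi}, this gives (S4). So the induction hypothesis applies to the new system.

By \eqref{e:corona}, \eqref{e:xi} and Doob's maximal inequality, $\|\sum_{\mathcal C}c_I\xi_I\|\lesssim\|f1_Q\|$. Therefore $\|\sum_{\mathcal C}c_I\Psi_I\|\le C\|f1_Q\|$. Now $S_Qf=\sum_{\mathcal C}c_I\Psi_I+\sum_iS_{Q_i}f$, and \eqref{e:quarter} gives
\[
|\langle S_Qf,\bD_Qp\rangle|\le C\|f1_Q\|\|\bD_Qp\|+\mathfrak D\sum_i\|f1_{Q_i}\|\|\bD_{Q_i}p\|\le\big(C+\tfrac12\mathfrak D\big)\|f1_Q\|\|\bD_Qp\| .
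\]
The constant $C$ does not depend on $Q$ or $p$. Thus $\mathfrak D\le2C$, and \eqref{e:step1} completes the proof of Proposition \ref{p:tree}.\qed

\section{Completion of the Proof of the Main Theorem}

We first prove Proposition \ref{p:T1}. Taking components and rescaling $\sigma$, we may assume that $K$ is scalar and $\cA(X)+\cT(X)\le1$. Let $\mathcal N=\|T\|<\infty$. It suffices to prove
\begin{equation}\label{e:goal}
|\langle Tf,g\rangle|\le C+\tfrac12\mathcal N
\end{equation}
for $f,g$ of norm at most one that are supported in a ball $B$. Subtracting multiples of $1_B$ costs at most $2$, by the testing conditions. So we may assume that $f$ and $g$ have mean zero.

\subsection{Reduction to good cubes}
Let $\cD,\cD'$ be independent random systems as in Theorem \ref{t:cubes}. Put $\varepsilon=\kappa/(8m)$, where $m=N_1+2$. Call $J\in\cD'_j$ \emph{good} if, for every $k\le j-r$, the ball $B(z_J,\delta^{\varepsilon j+(1-\varepsilon)k})$ lies in one cube of $\cD_k$. Good cubes of $\cD$ are defined symmetrically. We take $r$ so large that these balls contain $8B_J$. Given its own system, a cube fails to be good with probability $\lesssim\delta^{\varepsilon\zeta r}$.

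Choose a generation so coarse that, with probability at least $0.9$, the ball $B$ lies in single cubes $I_0\in\cD$ and $J_0\in\cD'$ of that generation. Off this event we use $|\langle Tf,g\rangle|\le\mathcal N$. On it, $f=\sum_{I\subset I_0}f_I$ and $g=\sum_{J\subset J_0}g_J$.

For $r$ large, and now fixed, deleting the Haar differences at cubes that are not good costs at most $\mathcal N/10$ in expectation. Let $f_i$ and $g_j$ be the sums of the remaining differences in generations $i$ and $j$. We must estimate $\sum_{i,j}\langle Tf_i,g_j\rangle$. We stop at a last generation, on which no bound will depend.

\subsection{Comparable scales}
Let $i\le j\le i+r$; the case $j<i\le j+r$ is symmetric. By the cancellation of $g_J$ and \eqref{e:scale},
\[
\langle Tf_i,g_j\rangle=\sum_J\langle T(f_i1_{4B_J}),g_J\rangle+O(\|f_i\|\|g_j\|).
\]
Fix $J$, and let $\phi=f_i1_{4B_J}$, $\psi=g_J$ and $t=\tau\delta^{j+1}$, with $\tau$ small. Let $U$ be the set of $y$ for which $B(y,t)$ meets two cubes of $\cD'_{j+1}$. Define $V$ in the same way using $\cD_{i+1}$.

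Apply Lemma \ref{l:balls} to the average of the normalized measures $|\phi|^2\sigma$ and $|\psi|^2\omega$, with $\eta=\tau^2/2$. Let $\phi_0$ be the restriction of $\phi$ to those balls that lie in one cube of $\cD'_{j+1}$. Let $\psi_0$ be the restriction of $\psi$ to those that lie in one cube of $\cD_{i+1}$. Then
\[
\|\phi-\phi_0\|\le\tau\|\phi\|+\|\phi1_U\|,\qquad\|\psi-\psi_0\|\le\tau\|\psi\|+\|\psi1_V\| .
\]
In $\langle T\phi_0,\psi_0\rangle$, the pairs of different balls contribute at most $C_\tau\|\phi\|\|\psi\|$, by \eqref{e:scale}. On a ball where neither $\phi_0$ nor $\psi_0$ vanishes, both are constant, and the testing condition applies. Summing over $J$, we obtain
\[
|\langle Tf_i,g_j\rangle|\lesssim(C_\tau+\tau\mathcal N)\|f_i\|\|g_j\|+\mathcal N\big(\|f_i1_U\|\|g_j\|+\|f_i\|\|g_j1_V\|\big).
\]
The function $|f_i|$ is at most the modulus of the full martingale difference of $f$, which depends only on $\cD$. The set $U$ depends only on $\cD'$, and contains a given point with probability $\lesssim\tau^\zeta$. The same holds for $g_j$ and $V$. So the expected sum over $|i-j|\le r$ is $\lesssim r(C_\tau+\tau^{\zeta/2}\mathcal N)$. For small $\tau$ this is at most $C+\mathcal N/10$.

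\subsection{Separated scales}
Let $j>i+r$; the opposite case is symmetric. A good cube $J\in\cD_j'$ lies in some $I\in\cD_{i+1}$, and
\begin{equation}\label{e:good}
B(z_J,t_J)\subset I,\qquad t_J:=[J:I]^\varepsilon\,l(I).
\end{equation}
By cancellation and \eqref{e:scale}, the terms $\langle T(f_i1_{X\setminus I}),g_J\rangle$ add up to $\lesssim\delta^{\kappa(1-\varepsilon)(j-i)}\|f_i\|\|g_j\|$. This is summable in $i$ and $j$.

Let $\cJ$ be the family of good cubes in use, and let $D_J$ be the projection onto the space $H_J\subset L^2(\omega)$ of Haar differences at $J$. Put
\[
\Phi_I=(D_JT1_I)_{J\in\cJ(I)},\qquad\Psi_I=\Phi_I-\sum_{\hat L=I}\Phi_L,\qquad q_I(x)=\int_{\hat I\setminus I}K(x,y)\,d\sigma(y).
\]
The remaining terms add up to $\langle S\sum_if_i,\sum_jg_j\rangle$. By Proposition \ref{p:tree}, it is enough to check that these objects form a system for $\cP=\cP_{m'}$, where $m'=4m+2N_1$. Conditions (S1) and (S2) are immediate.

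\emph{Verification of {\rm(S3)}.} Suppose that $B(z,t)\subset I$, $t\le l(I)$ and $s\le t/2$. Integrating the kernel estimates in $y$, we find
\begin{equation}\label{e:field}
\osc_{B(z,s)}q_I\lesssim\Big(\frac st\Big)^\kappa\Big(\frac{l(I)}t\Big)^{N_1}\theta(\hat I),\qquad\inf_{p\in\cP}\sup_{B(z,s)}|q_I-p|\lesssim\Big(\frac st\Big)^{m'}\Big(\frac{l(I)}t\Big)^{N_1}\theta(\hat I).
\end{equation}
By \eqref{e:good} and the choice of $\varepsilon$, this gives
\begin{equation}\label{e:half}
\osc_Jq_I\lesssim[J:I]^{\kappa/2}\theta(\hat I)\qquad(J\in\cJ(I)).
\end{equation}

Now let $L\subset I$, $J\in\cJ(L)$, $u=[L:I]$ and $t=u^{1/2}l(I)$. If $t$ is less than four times the radius of $B_L$, then $u\gtrsim1$ and $p=0$ works. So assume otherwise.

If $B(z_L,t)\not\subset I$, then $t_J\le2t$, that is, $[J:I]^\varepsilon\le2u^{1/2}$. Hence $[J:I]^{\kappa/2}\lesssim u^m[J:L]^{\kappa/4}$, and $p=0$ works again.

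If $B(z_L,t)\subset I$, then \eqref{e:field} provides $p$ with $|q_I-p|\lesssim u^{(m'-N_1)/2}\theta(\hat I)$ on $B_L$. By \eqref{e:field} and \eqref{e:poly}, both $\osc_Jq_I$ and $\osc_Jp$ are $\lesssim[J:L]^\kappa u^{-N_1/2}\theta(\hat I)$. The geometric mean of the two resulting bounds for $\osc_J(q_I-p)$ is $u^m[J:L]^{\kappa/2}\theta(\hat I)$, as required.

\emph{Verification of {\rm(S4)}.} Let $\varrho(x)=\min(l(I),\dist(x,X\setminus I))$. Choose points $w$ such that the balls $B(w,\varrho(w)/8)$ cover $\{\varrho>0\}$ and the balls $B_w:=B(w,\varrho(w)/2)\subset I$ have bounded overlap. Assign each $J\in\cJ(I)$ to a point $w$ with $z_J\in B(w,\varrho(w)/8)$. Then $B(z_J,t_J/4)\subset B_w$. As in \eqref{e:half},
\[
\|D_JT1_{I\setminus B_w}\|\lesssim[J:I]^{\kappa/2}\theta(I)\omega(J)^{1/2}.
\]
Therefore
\[
\|\Phi_I\|^2\lesssim\sum_w\|T1_{B_w}\|^2_{L^2(B_w,\omega)}+\theta(I)^2\omega(I)\lesssim\sigma(I).
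\]
This proves \eqref{e:goal}, and with it Proposition \ref{p:T1}.\qed

\subsection{Proof of Theorem \ref{t:main}}
Apply Proposition \ref{p:T1} to $T_E$ and the weights restricted to $E$. It gives $\cA(E)+\|T_E\|\approx\cA(E)+\cT(E)$. So Corollary \ref{c:local} yields the second inequality in \eqref{e:main}. The first is \eqref{e:lower}, which also gives $t_1\lesssim s_1$. Letting $n\to\infty$ in \eqref{e:main} gives $\lim s_n\approx\lim t_n$.

Suppose that $t_n\le Ct_{2n}$ for all $n$. Then $t_k\lesssim(n/k)^ct_n$ for $k\le n$ and some $c>0$. Taking $\beta=c$ gives $s_n\lesssim t_n$, and hence $(s_1\cdots s_n)^{1/n}\lesssim t_n$. Therefore
\[
t_n\lesssim t_{4n}\lesssim(s_1\cdots s_{2n})^{1/2n}\lesssim t_n^{1/2}s_n^{1/2},
\]
and $t_n\lesssim s_n$.

Suppose instead that $s_n\le Cs_{2n}$ for all $n$. Then $s_k\lesssim(n/k)^cs_n$ for $k\le n$, and \eqref{e:lower} gives $t_n\lesssim s_n$. Apply the second inequality in \eqref{e:main} at the index $Mn$, with $\beta=c+1$. The terms with $k\le n$ are $\lesssim s_{Mn}/M$, and can be absorbed when $M$ is large. Hence $s_n\lesssim s_{Mn}\lesssim t_n$.\qed

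\end{document}
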